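# A short proof of the quenched invariance principle on Delaunay triangulations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of Rousselle's quenched invariance principle for random walk on the Delaunay triangulation of a point process. One estimate on the Green function of a finite set replaces the percolation, heat-kernel and sublinearity arguments of the original proof. No Moser or De Giorgi iteration is used. The estimate needs only first moments. The same proof therefore gives the quenched invariance principle for ergodic conductances $c$ on $\mathbb Z^d$ under $\mathbb E c<\infty$ and $\mathbb E c^{-1}<\infty$, in every dimension $d\ge2$.

## 1. Introduction

Throughout, $d\ge2$. For a locally finite set $\xi\subset\mathbb R^d$, let $\operatorname{Vor}(x)$ be the Voronoi cell of $x\in\xi$. The Delaunay graph joins two points when their cells share a $(d-1)$-dimensional face. The variable speed walk $(X_t)$ jumps along each edge at rate 1. Its jump chain $(Z_k)$ is simple random walk.

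Let $\xi$ be a simple stationary point process with law $\mathbb P$ and Palm law $\mathbb P_0$. Convergence of processes is in the Skorokhod topology.

**Theorem 1.** *Suppose that $\mathbb P$ is ergodic and isotropic, that*

$$\mathbb P\big(\xi\cap[0,\ell]^d=\emptyset\big)\le e^{-\gamma\ell^d}\quad\text{for some $\gamma>0$ and all large $\ell$},\tag{V}$$

*and that $\mathbb E[\#(\xi\cap[0,1]^d)^2]$ and $\mathbb E_0[\deg(0)^2]$ are finite. Then there is a deterministic $\sigma^2>0$ with the following property. For $\mathbb P$-a.e. $\xi$ and every starting point in $\xi$, the process $(\varepsilon X_{t/\varepsilon^2})_{t\ge0}$ converges in law, as $\varepsilon\to0$, to Brownian motion with covariance $\sigma^2I$. The same holds for $Z$, with $\sigma^2/\mathbb E_0[\deg(0)]$ in place of $\sigma^2$.*

This contains the main theorem of Rousselle [R, Theorem 1], which assumes isotropy, general position, (V), and three further conditions:

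- (PM) consists of our two moment conditions and a fourth moment for the longest edge at $0$.
- (SD) says that a process of "good boxes" dominates a supercritical site percolation.
- (Er) says that the resulting coupling of $\xi$ with this percolation is ergodic under coordinate shifts.

The last two conditions imply that the marginal $\mathbb P$ is ergodic. This is the only consequence of them that we use.

### Previous work

Ferrari, Grisi and Groisman [FGG] constructed harmonic deformations of Delaunay triangulations and obtained a sublinear corrector for $d=2$. The only proof for general $d$ that I know is the 32-page paper [R]. Following Biskup and Prescott [BP], it shows that the corrector is uniformly sublinear. This requires:

- a percolation cluster of good boxes and an induced walk on it;
- polynomial growth, directional sublinearity and sublinearity on average of the corrector;
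- isoperimetric, heat-kernel and displacement bounds for the induced walk;
- a recursion over scales.

Faggionato and Tagliaferri [FT] recently proved moment bounds for weighted Delaunay graphs, with a view to applying general homogenization results.

On $\mathbb Z^d$, later proofs use Moser iteration or heat-kernel estimates [ADS, BS, BCKW]. For random subgraphs of $\mathbb Z^d$, the method of [DNS] also needs volume regularity and relative isoperimetry. For general ergodic nearest-neighbour conductances in $d\ge3$, the best result I know is that of Bella and Schäffner [BS]. It assumes $c\in L^\alpha$ and $1/c\in L^\beta$ with $1/\alpha+1/\beta<2/(d-1)$. First moments suffice for $d=2$ [Bi], and lower moments do not suffice in general [BBT]. The first-moment case for $d\ge3$ is recorded as open in [DNS, BCKW].

### What is new

Lemma 3 and Proposition 4 below replace all four items in the list above, that is, Sections 3–9 of [R]. We show directly that the corrector is small at the exit point of an *arbitrary* subset of a ball. Uniform sublinearity of the corrector is neither used nor claimed.

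The key observation is that any integrable stationary weight is dominated by a fixed one when both are summed against a finitely supported nonnegative function that is subharmonic off the origin. A power of the Green function is such a function. The Euclidean Sobolev inequality then closes the estimate in one step.

Allowing conductances costs only notation, so we prove the more general Theorem 2. It also settles the first-moment case on $\mathbb Z^d$ (Corollary 5). No result of [R] is used.

Several ideas are borrowed. The construction of the corrector is standard [MP]. Controlling it only along the path goes back to Kipnis and Varadhan [KV] in the averaged setting. This was done for periodic media by Ba and Mathieu [BM] and proposed for the quenched problem in [BCKW]. The proof of Lemma 3 adapts Garsia's proof [G] of Hopf's maximal ergodic theorem. Testing an equation against a bounded function of its solution, as in Proposition 4, is a classical device for equations with measure data; see Boccardo and Gallouët [BG].

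## 2. Setting and standard tools

An *environment* $\omega=(\xi,c)$ consists of a nonempty locally finite set $\xi\subset\mathbb R^d$ with bounded Voronoi cells, and conductances $c_{xy}=c_{yx}\ge0$ between distinct points of $\xi$. Write $x\sim y$ if $c_{xy}>0$. Let $a_{xy}$ be the $(d-1)$-dimensional area of $\operatorname{Vor}(x)\cap\operatorname{Vor}(y)$.

We require that each point has finitely many neighbours, and that $x\sim y$ whenever $a_{xy}>0$. The graph is infinite. It is connected, because a generic segment meets finitely many cells and passes between them through facets. For Theorem 1, take $c=1$ on Delaunay edges and $c=0$ elsewhere.

Put

$$Lf(x)=\sum_{y\sim x}c_{xy}\big(f(y)-f(x)\big),\qquad \pi(x)=\sum_{y\sim x}c_{xy},\qquad v(x)=\min\{1,|\operatorname{Vor}(x)|\}>0 .$$

The walk $X$ has generator $L$, and its jump chain $Z$ has transition probabilities $c_{xy}/\pi(x)$. We write $P^\omega,E^\omega$ for the walks started at $0$. If $u$ has finite support and $f$ is arbitrary, then

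$$-\sum_x u\,Lf=\sum_{\text{edges }\{x,y\}}c_{xy}\big(u(x)-u(y)\big)\big(f(x)-f(y)\big)=-\sum_x f\,Lu.\tag{1}$$

Let $\theta_x\omega$ be $\omega$ translated by $-x$. Let $\mathbb P$ be a stationary ergodic law on environments, with intensity $\lambda\in(0,\infty)$. Its Palm law is defined by

$$\mathbb E\sum_{x\in\xi\cap A}h(\theta_x\omega)=\lambda|A|\,\mathbb E_0h\qquad(h\ge0,\ A\subset\mathbb R^d\text{ Borel}).\tag{2}$$

A function $h$ of the environment is also viewed as a function on $\xi$, by $h(x)=h(\theta_x\omega)$. By (2), a property holds $\mathbb P_0$-a.s. if and only if, $\mathbb P$-a.s., it holds for $\theta_x\omega$ at every $x\in\xi$. In that case it also holds $\mathbb P_0$-a.s. at every $x\in\xi$.

**Theorem 2.** *Assume*

$$\mathbb E_0\sum_{x\sim0}\Big(c_{0x}(1+|x|^2)+\frac{a_{0x}^2}{c_{0x}}\Big)<\infty.\tag{M}$$

*Then, for $\mathbb P$-a.e. $\omega$ and every starting point, $\varepsilon X_{t/\varepsilon^2}$ converges in law to Brownian motion with a deterministic positive definite covariance $\Sigma$. The same holds for $Z$, with covariance $\Sigma/\mathbb E_0\pi$. If $\mathbb P$ is isotropic, then $\Sigma=\sigma^2I$.*

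Besides Birkhoff's theorem and basic facts about Markov chains and weak convergence, we use four textbook results. Let $B_r$ be the closed Euclidean ball of radius $r$ about $0$.

**(T1) Mass transport** [DV, Ch. 13]. For nonnegative or absolutely summable $F$,

$$\mathbb E_0\sum_{x\in\xi}F(\omega,x)=\mathbb E_0\sum_{x\in\xi}F(\theta_x\omega,-x).$$

**(T2) Spatial ergodic theorem** [DV, Chs. 12–13]. If $h\in L^1(\mathbb P_0)$, then $r^{-d}\sum_{x\in\xi\cap B_r}h(x)$ converges $\mathbb P_0$-a.s. to a finite limit. In particular, it is bounded over $r\ge1$.

**(T3) Sobolev inequality** [EG, §5.6]. Let $q=d/(d-1)$. The $L^q$ norm of a function in $BV(\mathbb R^d)$ is at most $C_d$ times its total variation. Given $u:\xi\to[0,\infty)$ with finite support, apply this to the function equal to $u(x)$ on $\operatorname{Vor}(x)$. This gives

$$\Big(\sum_xu^q\,v\Big)^{1/q}\le C_d\sum_{\text{edges }\{x,y\}}a_{xy}\,|u(x)-u(y)|.\tag{3}$$

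**(T4) Martingale invariance principle** [H]. Let $M$ be a square-integrable martingale in $\mathbb R^d$, with $M_0=0$ and increments $\Delta_k=M_{k+1}-M_k$. Suppose that, almost surely, for a deterministic matrix $A$ and every $\delta>0$,

$$\frac1n\sum_{k<n}E[\Delta_k\Delta_k^{\mathsf T}\mid\mathcal F_k]\to A,\qquad \frac1n\sum_{k<n}E\big[|\Delta_k|^2\mathbf 1_{|\Delta_k|>\delta\sqrt n}\mid\mathcal F_k\big]\to0 .$$

Then $\varepsilon M_{\lfloor t/\varepsilon^2\rfloor}$ converges in law to Brownian motion with covariance $A$.

We assume (M) in Sections 3–5.

## 3. Comparison of weights

**Lemma 3.** *Let $0\le h\in L^1(\mathbb P_0)$. For $\mathbb P_0$-a.e. $\omega$ there is $K<\infty$ such that*

$$\sum_xu(x)h(x)\le K\sum_xu(x)v(x)$$

*for every finitely supported $u\ge0$ with $Lu\ge0$ on $\xi\setminus\{0\}$.*

*Proof.* Fix an integer $K\ge1$ and let $f=h-Kv$. Define functions of the environment by $W_0=0$ and

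$$\pi(x)W_{n+1}(x)=\Big(f(x)+\sum_{y\sim x}c_{xy}W_n(y)\Big)_+ .\tag{4}$$

By induction the $W_n$ increase. Call their limit $W\in[0,\infty]$.

By (T1), $\mathbb E_0\sum_{y\sim0}c_{0y}W_n(y)=\mathbb E_0[\pi W_n]$. Induction in (4) therefore gives $\mathbb E_0[\pi W_n]\le n\,\mathbb E_0h$. Hence $LW_n(0)$ is integrable with mean zero.

Where $W_n>0$, we have $W_{n+1}\ge W_n>0$, so (4) gives $f\ge-LW_n$. Where $W_n=0$, we have $0\ge-LW_n$. Thus $f\,\mathbf 1_{W_n>0}\ge-LW_n$. Taking expectations and letting $n\to\infty$, we obtain

$$K\,\mathbb E_0[v\,\mathbf 1_{W>0}]\le\mathbb E_0h .$$

Since $v>0$, the event that $W(0)>0$ for every $K$ is null. So for a.e. $\omega$ we can choose $K$ with $W(0)=0$.

Passing to the limit in (4) gives

$$\pi(x)W(x)\ge f(x)+\sum_{y\sim x}c_{xy}W(y).$$

Thus if $W$ is finite at a point, it is finite at the neighbours of that point. By connectedness, $W$ is finite on $\xi$, and $f\le-LW$. By (1),

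$$\sum_xuf\le-\sum_xu\,LW=-\sum_xW\,Lu\le0 .$$

The last inequality holds because $W\ge0$, $W(0)=0$, and $Lu\ge0$ off $0$. ∎

## 4. The exit estimate

**Proposition 4.** *Let $0\le h\in L^1(\mathbb P_0)$. For $\mathbb P_0$-a.e. $\omega$ there is $K<\infty$ with the following property. Let $r\ge1$, let $0\in D\subset\xi\cap B_r$, and let $\tau=\min\{k:Z_k\notin D\}$. If $f:\xi\to\mathbb R$ satisfies*

$$\sum_{y\sim x}c_{xy}\big(f(y)-f(x)\big)^2\le h(x)\qquad\text{for all }x\in\xi,\tag{5}$$

*then $|E^\omega f(Z_\tau)-f(0)|\le Kr$.*

*Proof.* By (M), we may enlarge $h$ so that $h(x)\ge1+\sum_{y\sim x}a_{xy}^2/c_{xy}$. Fix an $\omega$ for which (T2) and Lemma 3 hold for $h$. Below, $K$ denotes finite constants that depend on $\omega,h,d$, but not on $r,D,f$.

The set $D$ is finite, so $E^\omega\tau<\infty$. The Green function

$$g(x)=\pi(x)^{-1}E^\omega\#\{0\le k<\tau:Z_k=x\}$$

is nonnegative, vanishes off $D$, and satisfies $Lg=-\mathbf 1_{\{0\}}$ on $D$. In particular, $Lg\ge0$ on all of $\xi\setminus\{0\}$. Dynkin's formula reads

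$$E^\omega f(Z_\tau)-f(0)=\sum_xg\,Lf.\tag{6}$$

Let $p=1+1/d$, so that $1<p<q\le2$. Set

$$u=r^{d-2}g,\qquad \langle F\rangle=r^{-d}\sum_{x\in D}F(x),\qquad S=\langle u^qv\rangle^{1/q}<\infty .$$

Let $\sum'$ denote the sum over ordered pairs $x\sim y$ with $u(x)>u(y)$. In every such pair, $x\in D$. Call edge weights $b_{xy}\ge0$ *admissible* if $\sum_{y\sim x}b_{xy}^2/c_{xy}\le h(x)$ for all $x$, and put

$$I(b)=r^{1-d}\sum\nolimits' b_{xy}\big(u(x)-u(y)\big).$$

We claim that $I(b)\le K$ for all admissible $b$.

*Energy bound.* Let $w(x)=\int_0^{u(x)}(1+t)^{-p}\,dt$. Then $w$ vanishes off $D$, and $w\le1/(p-1)=d$. Since the integrand is decreasing, (1) gives

$$\sum\nolimits' c_{xy}\frac{(u(x)-u(y))^2}{(1+u(x))^p}\le\sum\nolimits' c_{xy}\big(u(x)-u(y)\big)\big(w(x)-w(y)\big)=-\sum_xw\,Lu=r^{d-2}w(0)\le d\,r^{d-2}.$$

By Cauchy–Schwarz, every admissible $b$ therefore satisfies

$$I(b)^2\le d\,r^{-d}\sum\nolimits'(1+u(x))^p\,\frac{b_{xy}^2}{c_{xy}}\le d\,\big\langle(1+u)^ph\big\rangle\le2d\big(\langle h\rangle+\langle u^ph\rangle\big).$$

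*Change of weight.* By (T2), $\langle v\rangle\le\langle h\rangle\le K$. By Jensen's inequality, $L(u^p)\ge0$ off $0$. Lemma 3 applied to $u^p$, followed by Hölder's inequality, gives

$$\langle u^ph\rangle\le K\langle u^pv\rangle\le K\langle v\rangle^{1-p/q}S^p .$$

Consequently,

$$I(b)^2\le K(1+S^p)\qquad\text{for all admissible }b.\tag{7}$$

*Closing the estimate.* The face areas $a$ are admissible, and (3) says that $S\le C_dI(a)$. So (7) gives $S^2\le K(1+S^p)$. Since $p<2$, this forces $S\le K$. Now (7) proves the claim.

Finally, the weights $b_{xy}=c_{xy}|f(x)-f(y)|$ are admissible by (5). By (6) and (1),

$$|E^\omega f(Z_\tau)-f(0)|\le r\,I(b)\le Kr.\qquad∎$$

## 5. Proof of Theorem 2

By the remark after (2), it suffices to treat the walk started at $0$, for $\mathbb P_0$-a.e. $\omega$. Put $m=\mathbb E_0\pi$.

### Step 1. The corrector

Let $\mathcal H$ be the Hilbert space of $\mathbb R^d$-valued fields $F(\omega,x)$, defined for $x\sim0$, with

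$$\|F\|^2=\mathbb E_0\sum_{x\sim0}c_{0x}|F(\omega,x)|^2<\infty .$$

By (M), $\mathcal H$ contains the position field $x$. It also contains the gradient $\nabla\psi(\omega,x)=\psi(\theta_x\omega)-\psi(\omega)$ of every bounded measurable $\mathbb R^d$-valued $\psi$. Call $F$ antisymmetric if $F(\theta_x\omega,-x)=-F(\omega,x)$. For antisymmetric $F\in\mathcal H$, (T1) gives

$$(F,\nabla\psi)_{\mathcal H}=-2\,\mathbb E_0\Big[\psi\cdot\sum_{x\sim0}c_{0x}F(\omega,x)\Big].\tag{8}$$

Let $\chi$ be the orthogonal projection of the position field onto the closure of the gradients. Choose bounded $\psi_j$ with $\|\chi-\nabla\psi_j\|^2\le8^{-j}$. Then

$$h(\omega)=\sum_{j\ge1}4^j\sum_{x\sim0}c_{0x}\big|(\chi-\nabla\psi_j)(\omega,x)\big|^2\tag{9}$$

is integrable, so almost surely it is finite at every vertex. Hence $\psi_j(y)-\psi_j(x)\to\chi(\theta_x\omega,y-x)$ on every edge. By connectedness, the limit $\chi(x)=\lim_j(\psi_j(x)-\psi_j(0))$ exists for every $x\in\xi$. It satisfies

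$$\chi(0)=0,\qquad\chi(y)-\chi(x)=\chi(\theta_x\omega,y-x)\quad(x\sim y).\tag{10}$$

Put $\varphi(x)=x-\chi(x)$. As an element of $\mathcal H$, the field $\varphi$ is antisymmetric and orthogonal to all gradients. By (8), $L\varphi(0)=0$ almost surely. By (10), almost surely $L\varphi=0$ on all of $\xi$. So $M_k=\varphi(Z_k)$ is a martingale under $P^\omega$. Each $M_k$ takes finitely many values and is therefore square-integrable.

### Step 2. The martingale

By (T1), the Markov chain $\omega_k=\theta_{Z_k}\omega$ is reversible for the probability measure $\mathbb Q=(\pi/m)\,\mathbb P_0$.

This chain is ergodic. Indeed, the indicator of an invariant set almost surely takes equal values at neighbouring vertices, so it is constant on $\xi$. Its common value is a translation-invariant function under $\mathbb P$, and is therefore deterministic.

Birkhoff's theorem now gives, for a.e. $\omega$, the first condition of (T4) with $A=\Sigma/m$, where

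$$\Sigma=\mathbb E_0\sum_{x\sim0}c_{0x}\,\varphi(x)\varphi(x)^{\mathsf T}.$$

For every integer $\ell$, it also bounds the limit superior in the second condition by

$$m^{-1}\,\mathbb E_0\sum_{x\sim0}c_{0x}|\varphi(x)|^2\mathbf 1_{|\varphi(x)|>\ell}.$$

This tends to $0$ as $\ell\to\infty$. So for a.e. $\omega$, the process $\varepsilon M_{\lfloor t/\varepsilon^2\rfloor}$ converges to Brownian motion with covariance $\Sigma/m$.

### Step 3. The corrector is negligible along the path

By (9) and (10), all the functions

$$f_j(x)=2^j\,\big|\chi(x)-\psi_j(x)+\psi_j(0)\big|$$

satisfy (5) with the same $h$, and $f_j(0)=0$. Proposition 4 gives a single $K=K(\omega)$ such that, for all $j$, all $r\ge1$ and all $0\in D\subset\xi\cap B_r$,

$$E^\omega|\chi(Z_\tau)|\le2\sup|\psi_j|+2^{-j}Kr.\tag{11}$$

Fix $0<\delta<1<R$. Take $r=R\sqrt n$ and

$$D=\{x\in\xi:\ |x|\le R\sqrt n,\ |\chi(x)|\le\delta\sqrt n\}.$$

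Suppose that $|\chi(Z_k)|>\delta\sqrt n$ for some $k\le n$. Then $\tau\le n$, and either $|\chi(Z_\tau)|>\delta\sqrt n$ or $|M_\tau|>(R-\delta)\sqrt n$. By (11) and Markov's inequality,

$$P^\omega\Big(\max_{k\le n}|\chi(Z_k)|>\delta\sqrt n\Big)\le\frac{2\sup|\psi_j|}{\delta\sqrt n}+\frac{2^{-j}KR}{\delta}+P^\omega\Big(\max_{k\le n}|M_k|>(R-\delta)\sqrt n\Big).$$

Let $n\to\infty$, then $j\to\infty$, then $R\to\infty$. By Step 2, the right side tends to $0$. Since $Z_k=M_k+\chi(Z_k)$, the process $\varepsilon Z_{\lfloor t/\varepsilon^2\rfloor}$ has the same Brownian limit as the rescaled martingale.

### Step 4. Continuous time

The holding times of $X$ are $\eta_k/\pi(Z_k)$, where the $\eta_k$ are i.i.d. mean-one exponentials independent of $(\omega,Z)$. Under $\mathbb Q$, the sequence $(\omega_k,\eta_k)$ is stationary and ergodic, being the product of an ergodic sequence and an i.i.d. one. Hence, almost surely,

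$$\frac1n\sum_{k<n}\frac{\eta_k}{\pi(Z_k)}\longrightarrow\mathbb E_{\mathbb Q}[1/\pi]=\frac1m .$$

So $X$ does not explode, and its number of jumps $N(t)$ satisfies $N(t)/t\to m$. Thus $\varepsilon^2N(t/\varepsilon^2)\to mt$ locally uniformly in $t$. Since $X_t=Z_{N(t)}$ and the limit in Step 3 is continuous, $\varepsilon X_{t/\varepsilon^2}$ converges to Brownian motion with covariance $\Sigma$.

### Step 5. The covariance

Fix a unit vector $e$ and set

$$J(\omega,x)=\frac{a_{0x}}{c_{0x}}\,\frac{e\cdot x}{|x|}\,e .$$

This field is antisymmetric, and it lies in $\mathcal H$ by (M). The facets of the polytope $\operatorname{Vor}(0)$ have areas $a_{0x}$ and outer normals $x/|x|$. The divergence theorem therefore gives $\sum_{x\sim0}a_{0x}\,x/|x|=0$. By (8), $J$ is orthogonal to all gradients, and hence to $\chi$. Therefore

$$(J,\varphi)_{\mathcal H}=\mathbb E_0\sum_{x\sim0}a_{0x}\frac{(e\cdot x)^2}{|x|}>0,$$

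because the normals of a bounded polytope span $\mathbb R^d$. So $e\cdot\varphi$ is not the zero field, which means that $e\cdot\Sigma e>0$.

Finally, the definition of $\chi$ as a projection gives

$$e\cdot\Sigma e=\inf_\psi\ \mathbb E_0\sum_{x\sim0}c_{0x}\big(e\cdot x-\psi(x)+\psi(0)\big)^2,$$

where the infimum is over bounded measurable real functions of the environment. If $\mathbb P$ is isotropic, then so is $\mathbb P_0$, by (2). The infimum is then the same for all unit vectors $e$, so $\Sigma=\sigma^2I$. ∎

## 6. Proof of Theorem 1

The hypotheses give $0<\lambda<\infty$. It remains to check that the cells are bounded and that (M) holds for unit conductances on Delaunay edges. Let

$$\rho(x)=\sup\{|z-x|:z\in\operatorname{Vor}(x)\}.$$

Suppose that $x\in\xi\cap[0,1]^d$ and $\rho(x)>r\ge\sqrt d$. By convexity, some $z\in\operatorname{Vor}(x)$ has $|z-x|=r$. The open ball of radius $r$ about $z$ contains no point of $\xi$. In the grid of mesh $\ell=r/(2\sqrt d)$, a closed cube containing $z$ is therefore empty, and it lies in $B_{3r}$.

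The number of grid cubes in $B_{3r}$ is at most a constant $C$ depending only on $d$. By (2), Cauchy–Schwarz and (V), for large $r$,

$$\lambda\,\mathbb P_0(\rho>r)\le\mathbb E\big[\#(\xi\cap[0,1]^d)^2\big]^{1/2}\,\big(Ce^{-\gamma\ell^d}\big)^{1/2}.$$

So $\rho$ has all moments under $\mathbb P_0$. In particular, almost surely all cells are bounded.

Every Delaunay neighbour $x$ of $0$ satisfies $|x|\le2\rho$ and $a_{0x}\le(2\rho)^{d-1}$. The expectation in (M) is thus at most

$$\mathbb E_0\Big[\deg(0)\big(1+4\rho^2+(2\rho)^{2d-2}\big)\Big],$$

which is finite by Cauchy–Schwarz. Theorem 2 applies, with $\pi=\deg$. ∎

## 7. A consequence for the lattice

**Corollary 5.** *Let $(c_{xy})$ be stationary ergodic symmetric conductances on $\mathbb Z^d$, $d\ge2$, such that almost surely each vertex has finitely many neighbours. Suppose that*

$$\mathbb E\sum_xc_{0x}|x|^2<\infty\qquad\text{and}\qquad\mathbb E[1/c_{0x}]<\infty\ \text{ for }|x|=1.$$

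*Then $X$ and $Z$ satisfy the quenched invariance principle, with deterministic nondegenerate covariance.*

*Proof.* Translate the weighted lattice by an independent uniform vector in $[0,1)^d$. This gives a stationary ergodic environment whose Palm law is the original law. Its cells are unit cubes, so $a_{xy}=\mathbf 1_{|x-y|=1}$. The hypotheses imply (M), and Theorem 2 applies. ∎

For nearest-neighbour conductances, this is the first-moment case discussed in the introduction. The corollary also covers long-range percolation with all nearest-neighbour edges present and connection probabilities $|x|^{-s+o(1)}$, for every $s>d+2$. The range $d+2<s\le2d$ was posed as a problem in [BCKW].
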